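\documentclass[10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\s}{\sigma}
\newcommand{\ii}{{\rm i}}\newcommand{\der}{{\rm d}}\newcommand{\sw}{\mathsf w}
\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

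\begin{document}
\title{\bf Maximal tori in smooth Hamiltonian PDEs:\\
failure of the KAM theorem and instability of typical solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the KAM theorem on maximal tori does not extend from analytic to $C^\infty$ nonlinear Schr\"odinger equations on the circle. For a random convolution potential we construct a smooth, local, autonomous nonlinearity such that a random initial datum of size $\e$ reaches size $\e^{-1/2}$ in a Sobolev norm, with probability tending to one as $\e\to0$. For a generic smooth nonlinearity, along a sequence of amplitudes, typical solutions lie on no invariant torus which is polynomially close to a linear one. The same holds, without external parameters, for generic flat perturbations of the cubic NLS equation. The mechanism is infinite-dimensional: evaluated on a wave with infinitely many frequencies, a smooth nonlinearity can act as a white noise.
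\end{abstract}

\tableofcontents

\section{Introduction}

In finite dimension the KAM theorem does not need analyticity. Since the work of Moser \cite{Mos} and P\"oschel \cite{Po} it is known that most Lagrangian tori of a non-degenerate integrable system survive any perturbation which is small in $C^\infty$. Finite-dimensional tori of Hamiltonian PDEs persist in the differentiable category as well \cite{BKM}, but they carry only exceptional solutions. A typical solution excites all the modes, and its behaviour depends on the fate of the maximal tori. Corsi, Gentile and Procesi \cite{CGP} ask, for infinitely many rotators, which regularity of the perturbation makes such tori persist. They give sufficient analyticity conditions, and raise the possibility that in weaker topologies the surviving tori are very special. Here we show that, for PDEs, smoothness is indeed not enough.

Consider the nonlinear Schr\"odinger (NLS) equation
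\begin{equation}\label{nls}
\ii u_t=-u_{xx}+V*u+f(|u|^2)u,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $f$ is real and the convolution multiplies the $j$-th Fourier coefficient $u_j$ by $V_j\in\R$. For analytic $f$ and most $V$, maximal tori were constructed by Bourgain \cite{B05}; see also refs.~\cite{BMP,Cong,CGP2}. Biasco, Corsi, Gentile and Procesi \cite{BCGP} proved, for the quintic equation, that most small Gevrey data give almost-periodic solutions, which remain small forever. For $V=0$ and analytic $f$ with $f'(0)\ne0$, infinite-dimensional tori were found by Bernier, Gr\'ebert and Robert \cite{BGR}, and Lagrangian ones by Bernier and Procesi \cite{BP}. If $f$ is only $C^\infty$, then for typical $V$ smooth data of size $\e$ are still stable for times longer than any power of $1/\e$ \cite{BG}. By analogy with finite dimension, one may expect most of them to be stable for all times.

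We prove instead that
\begin{enumerate}
\itemsep0em
\item there is $f\in C^\infty$ such that, for most $V$, \emph{most} small solutions become large in a Sobolev norm;
\item for a generic $f\in C^\infty$ and most $V$, the conclusion of the KAM theorem fails for most data of suitable, arbitrarily small, amplitudes;
\item the same failure occurs for $V=0$ and generic flat perturbations of the integrable case $f(y)=y$.
\end{enumerate}

To see why, take a datum of size $\e$ and a nonlinearity which, in the variable $w=u/\e$, has amplitude $\delta=n^{-k}$ and oscillates with a large frequency $n$. Smoothness at the origin only requires that $k\to\infty$ as $\e\to0$, no matter how slowly. On a linear wave with $d$ active modes such a function has about $n^d$ harmonics of comparable size, whose frequencies are spaced by about $n^{1-d}$. If $d$ is fixed and $k\gg d$, the resonances are well separated and KAM theory applies. On a maximal torus, however, we may always take $d\gg k$. Then the resonances overlap, in the sense of Chirikov \cite{Ch}, and up to the time $\delta^{-2}$ the spectrum cannot be distinguished from a continuous one. All the modes $|j|\ll\sqrt n$ are driven by a white noise. We are able to follow them until they have moved by $n^{-C}$, with $C$ \emph{independent of $k$}, and this is enough to produce a large Sobolev norm.

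For $d$ rotators it is known, after Herman, that the number of derivatives needed in KAM theory grows with $d$; see Cheng and Wang \cite{CW} and Wang \cite{W}. Those examples use specially designed functions of all the $d$ angles, whereas in \eqref{nls} only one function of one variable is available. For PDEs, the closest result we know is by Tong and Li \cite{TL2}. For the quintic equation with one specially constructed Diophantine potential, they exclude tori from a relative neighbourhood of a polynomially decaying sequence of actions. In the positive direction, the same authors linearize suitable $C^\infty$ vector fields on the infinite-dimensional torus \cite{TL}. Growth of Sobolev norms was obtained by Bourgain \cite{B96} for suitably designed equations, by Kuksin \cite{K96} for small dispersion, and for the cubic NLS equation on $\T^2$ starting from ref.~\cite{CKSTT}. These results concern large or specially chosen data, while ours concern typical small ones.

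Our technique has a probabilistic and a deterministic part. First we prove square-root cancellations, from above and from below, for the nonlinearity evaluated on the linear flow. Then we pass to the nonlinear flow by a multiscale summation. The latter is a borderline case of the nonlinear Young integration of Catellier and Gubinelli \cite{CG}, and the seminorm \eqref{star} below is modelled on their notion of irregular curve.

\section{Functional setting and main results}\label{setting}

We identify a function on $\T$ with its Fourier coefficients, and set $\jap j=1+|j|$. For integer $\s\ge0$ we denote by $X^\s$ the Banach algebra with norm $\|u\|_\s=\sum_j\jap j^\s|u_j|$.

\begin{defi}\label{random}
Let $\theta_j$ and $p_j$, $j\in\Z$, be independent random variables, uniformly distributed on $\T$ and on $[-1,1]$ respectively. Set
\[
\phi(x)=\sum_{j\in\Z}a_je^{\ii(\theta_j+jx)} .
\]
We consider two cases.
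\begin{itemize}
\itemsep0em
\item[{\rm A.}] \emph{External parameters.} $V_j=\gamma_jp_j$, where $\gamma_j=\rho\jap j^{-q}$ with $\rho>0$ and $q\ge0$, while $a\in X^4$ is a given sequence of positive numbers.
\item[{\rm B.}] \emph{No external parameters.} $V=0$ and $a_j=\sqrt{\gamma_j(2+p_j)}$, where $\gamma_j>0$ and $\{\sqrt{\gamma_j}\}\in X^4$.
\end{itemize}
\end{defi}

Our main result is the following.

\begin{theo}\label{main}
Consider case {\rm A}, with $a\in H^{20}$. If the sequence $y_i>0$ tends to zero fast enough, the function
\begin{equation}\label{f}
f(y)=\cos\frac1y\;\prod_{i\ge1}\frac{y}{y+y_i}\quad\hbox{for }y>0,\qquad f(y)=0\quad\hbox{for }y\le0,
\end{equation}
is $C^\infty$ and has the following property. With probability tending to $1$ as $\e\to0$, every solution of \eqref{nls} with $u(0)\in H^{20}$ and $\|u(0)-\e\phi\|_1\le\e^{11}$ satisfies
\[
\sup_{t\ge0}\|u(t)\|_{H^{20}}\ge\e^{-1/2}.
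\]
The same holds if $a$ is a random positive sequence in $H^{20}$, independent of $(\theta,p)$.
\end{theo}

\begin{rmk}
The function $f$ depends only on $\rho$, $q$ and the law of $a$; in particular it is fixed before $V$ is drawn. It is bounded, so all solutions are global by conservation of mass and energy. The last assertion covers Gaussian data, whether of Sobolev, Gevrey or analytic regularity. The theorem shows that no invariant set of bounded $H^{20}$ norm, however irregular, comes within distance $\e^{11}$ of a typical point of the linear torus.
\end{rmk}

The function \eqref{f} is flat at the origin. To treat nonlinearities with a twist we use the following necessary condition for a solution to lie on a KAM torus.

\begin{defi}\label{type}
Let $\kappa>0$. The solution of \eqref{nls} with datum $\e\phi$ is \emph{of KAM type with exponent $\kappa$} if it exists for all $t\ge0$ and there is $\varpi\in\R$ such that its zeroth Fourier coefficient satisfies
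\begin{equation}\label{kamtype}
|u_0(t)-e^{-\ii\varpi t}u_0(0)|\le\e^{1+\kappa}\qquad\forall\,t\ge0 .
\end{equation}
\end{defi}

Suppose that $\e\phi$ lies on the image of a linear torus under a map which conjugates the flow to a rotation and moves points by at most $\e^{1+\kappa}/2$ in $L^2$. Then \eqref{kamtype} holds, whatever the frequencies and the regularity of the map. This is the kind of conclusion that KAM theorems provide; for instance, the displacement in ref.~\cite{BP} is at most $\e^{5/4}$.

\begin{theo}\label{main2}
In case {\rm A}, assume that $a\in X^\s$ for all $\s$, and let $\cF=C^\infty(\R,\R)$. In case {\rm B}, let $\cF$ be the set of $f\in C^\infty(\R,\R)$ such that $f(y)-y$ vanishes to infinite order at $0$. Endow $\cF$ with the topology of locally uniform convergence of all derivatives. Then, for every $f$ in a residual subset of $\cF$, there is a sequence $\e_m\to0$ such that, for every $\kappa>0$, the probability that the solution with datum $\e_m\phi$ is of KAM type with exponent $\kappa$ tends to $0$.
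\end{theo}

Both theorems rest on two estimates for the linear flow, which we now state. Fix $\eta=1/200$ and an integer $\s\ge1$ such that $a\in X^{\s+3}$, and let $n\to\infty$ along any sequence. We say that an event has \emph{high probability} if its probability tends to $1$. Unless otherwise stated, the constants $C,c>0$ do not depend on $n$, $\theta$ and $p$. We write $O(n^{-\infty})$ for a quantity which is $O(n^{-K})$ for all $K$. Set
\begin{equation}\label{h}
h(w)=\chi(|w|^2)\cos\bigl(n/|w|^2\bigr),\qquad w\in\C .
\end{equation}
Here $\chi=\chi_n$ is real, smooth on $(0,\infty)$ and \emph{admissible of order $k$}, with $k\ge5$. This means that it vanishes for $y\ge C$, that $|\chi^{(m)}(y)|\le C_my^{k-m}$ for all $m\ge0$, and that $\chi_n$ converges pointwise to a function $\chi_\infty$ with $\chi_\infty(\|a\|_0^2)\ne0$ almost surely. Define
\[
\begin{array}{llll}
\om_j=j^2+V_j,&\mu=1,&D=2&\hbox{in case A},\\[2pt]
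\om_j=j^2-\mu a_j^2,\quad&0<\mu\le n^{-5},\quad&D=3\quad&\hbox{in case B},
\end{array}
\]
and set $\tau=c_0/\mu$, with $c_0=(2+24\max_j\gamma_j)^{-1}$. In both cases the $\om_j$ are independent, and $\om_j$ is uniformly distributed on an interval of length $2\mu\gamma_j$. The \emph{free wave} is
\[
w(t,x)=\sum_ja_je^{\ii(\theta_j+jx-\om_jt)} .
\]

We work on a time interval $[0,T]$ with $\max\{2,\tau\}\le T\le n^{K}$, where $K$ is arbitrary but fixed. For continuous $g:[0,T]\to\C$ and $G:[0,T]\to X^\s$ we set
\begin{equation}\label{star}
|g|_*=\sup_{J,\varpi}\,(\tau|J|)^{-1/2}\Bigl|\int_Jg(t)e^{\ii\varpi t}\der t\Bigr|,\qquad\|G\|_\cS=\sum_j\jap j^\s|G_j|_* ,
\end{equation}
where $\varpi\in\R$ and $J$ runs over the subintervals of $[0,T]$. We write $\partial^\beta=\partial_w^{\beta_1}\partial_{\bar w}^{\beta_2}$. The following upper bound is proved in Section \ref{canc}.

\begin{prop}\label{upper}
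If $3(|\beta|+\s+5)<2k$, then with high probability
\begin{equation}\label{up}
\|\partial^\beta h(w)\|_\cS\le n^{|\beta|+\s+1+\eta}.
\end{equation}
\end{prop}

The matching lower bound is proved in Section \ref{res}. Set $g_j(t)=e^{\ii(\om_jt-\theta_j)}\,(h(w)w)_j(t)$.

\begin{prop}\label{lower}
Let either $g=g_j$ with $j=\lceil n^{1/2-\eta}\rceil$, or $g=\Im g_0$, and set $N=\lceil n^{2D+\eta}\rceil$. There is $K_0$, depending only on $\s$ and $q$, such that if $T\ge n^{K_0}\tau$ then with high probability there is an interval $J\subset[0,T]$ of length $T/N$ with
\[
\Bigl|\int_Jg(t)\,\der t\Bigr|\ge n^{-D/2-\eta}(\tau|J|)^{1/2}.
\]
\end{prop}

\begin{rmk}\label{gauge}
Adding the same number $\om_*$ to all the $\om_j$ leaves $g_j$ unchanged and multiplies $\partial^\beta h(w)$ by $e^{\ii(\beta_1-\beta_2)\om_*t}$. Hence it does not affect the conclusions of the two propositions.
\end{rmk}

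The essential point is that the gap between the two bounds is a power of $n$ which does not depend on $K$. In Section \ref{multi} we transfer them to the nonlinear flow. Theorem \ref{main} is then proved in Section \ref{growth}, and Theorem \ref{main2} in Sections \ref{nf} and \ref{destr}.

\section{Remarks and open problems}

Ref.~\cite{CGP} singles out two problems for PDEs: maximal tori of Sobolev regularity, which is also Kuksin's Problem 7.1 in ref.~\cite{K04}, and the equation ``cubic NLS plus higher order terms'' without external parameters. Case B includes actions of order $\jap j^{-M}$ for any $M>10$. Thus, if the higher order terms are merely smooth, persistence of most tori in the sense of Definition \ref{type} fails in both problems. Our results say nothing about analytic nonlinearities.

The conclusion of Theorem \ref{main2} is weaker than that of Theorem \ref{main}: it does not exclude almost-periodic motions on strongly distorted tori. The reason is that the twist converts a tiny diffusion of the actions into a displacement of the angles, and our control ends before the latter reaches $1/n$. We expect growth of Sobolev norms in this case too, but we do not prove it. Nor do we prove that the orbits in Theorem \ref{main} are unbounded, and we have not tried to optimize the exponent $20$.

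Finally, one would like to know the exact regularity threshold. Heuristically, an oscillation of frequency $n$ generates $\prod_j(1+na_j)$ harmonics. For $a_j=\jap j^{-\alpha}$ this suggests that the threshold is the Gevrey class of index $\alpha$. We leave this as a conjecture.

\section{Cancellations}\label{canc}

We start with the Fourier transform of $h$.

\begin{lemma}\label{fourier}
Let $G=n^{-|\beta|}\partial^\beta h$. If $3|\beta|<2k$, then $G$ is continuous and $|G|\le C$. If $3(|\beta|+3)<2k$, then
\[
G(w)=\int_\C\hat G(\xi)e^{\ii\Re(\xi w)}\der\xi,\qquad\int_\C|\hat G|\le Cn^3,\qquad\int_{|\xi|\le cn}|\hat G|=O(n^{-\infty}).
\]
\end{lemma}

\begin{proof}
$G$ is a finite sum of terms $b(w)e^{\pm\ii n/|w|^2}$, with $b$ supported in a fixed disc and $|\partial^\alpha b|\le C_\alpha|w|^{2k-3|\beta|-|\alpha|}$. This gives the first claim. Under the second assumption it gives $\|G\|_{C^3}\le Cn^3$, and hence the $L^1$ bound. For $|\xi|\le cn$, with $c$ small, the radial derivative of $\pm n/|w|^2-\Re(\xi w)$ has modulus at least $n/|w|^3$ on the disc. Hence each radial integration by parts gains a factor $C|w|^2/n$.
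\end{proof}

Write $\sw(\theta)=\sum_la_le^{\ii\theta_l}$, so that $w(t,x)=\sw(\{\theta_l+lx-\om_lt\}_l)$. By Landau's inequality \cite{La}, the Bessel functions satisfy
\[
|J_m(s)|\le\mathfrak b(s):=\min\{1,s^{-1/3}\}\qquad\forall\,m\in\Z,\ s\ge0 .
\]
Let $G_1,\dots,G_m$ be as in the second part of Lemma \ref{fourier}. Integrating over each $\theta_l$ separately we obtain, for any $\psi^1,\dots,\psi^m\in\R^\Z$ and any finitely supported $\nu\in\Z^\Z$,
\begin{equation}\label{bessel}
\Bigl|\E_\theta\Bigl[e^{\ii\nu\cdot\theta}\prod_{i=1}^mG_i(\sw(\theta+\psi^i))\Bigr]\Bigr|\le\int_{\C^m}\prod_i|\hat G_i(\xi_i)|\,\prod_l\mathfrak b\Bigl(a_l\Bigl|\sum_i\xi_ie^{\ii\psi^i_l}\Bigr|\Bigr)\der\xi .
\end{equation}
The next lemma is the place where we use that infinitely many modes are excited.

\begin{lemma}\label{isolated}
Let $m\ge2$. Uniformly over the points $(t_i,x_i)$ such that $|t_1-t_i|\ge\tau$ for all $i\ge2$, one has
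\[
\E_p\sup_\nu\Bigl|\E_\theta\Bigl[e^{\ii\nu\cdot\theta}\prod_{i=1}^mG_i(w(t_i,x_i))\Bigr]\Bigr|=O(n^{-\infty}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{fourier} we may restrict \eqref{bessel} to $|\xi_1|\ge cn$. In case B we also replace $a_l$ with its lower bound $\sqrt{\gamma_l}$. Fix $\xi$ and $l$, and set $S(\om)=\sum_i\xi_ie^{\ii(lx_i-\om t_i)}$. For $i\ge2$ let $s_i=\pi/(t_i-t_1)$. The operator
\[
S(\om)\longmapsto\tfrac12\bigl(S(\om)-e^{\ii s_it_i}S(\om+s_i)\bigr)
\]
multiplies each term of $S$ by a constant, which is $0$ for the $i$-th term and $1$ for the first one. Composing these operators we get $\sup_U|S|\ge|\xi_1|\ge cn$, where $U$ is the range of $\om_l$ enlarged by $m\pi/\tau$ on both sides.

The Tur\'an--Nazarov inequality \cite{Na} states that a sum $S$ of $m$ exponentials with real frequencies satisfies $\sup_U|S|\le(C|U|/|E|)^{m-1}\sup_E|S|$ for every measurable $E\subset U$, with an absolute constant $C$. Since $|U|\le C_l\mu\gamma_l$, the probability that $|S(\om_l)|\le\sqrt n$ is at most $C_ln^{-1/(2m)}$. Therefore the $l$-th factor in \eqref{bessel} has expectation at most $C_ln^{-1/(6m)}$. The factors are independent and bounded by $1$. Keeping $d$ of them we obtain the bound $C_d\,n^{3m-d/(6m)}$, and $d$ is arbitrary.
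\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $G=n^{-|\alpha|}\partial^\alpha h$, with $|\alpha|\le|\beta|+\s+2$, and $F=\int_J(G(w))_j\,e^{\ii\varpi t}\der t$. If $|J|\le\tau$, then trivially $|F|\le C(\tau|J|)^{1/2}$. If $|J|\ge\tau$, write $\E|F|^{2m}$ as an integral over $J^{2m}$. By Lemma \ref{isolated}, the configurations in which some time is at distance at least $\tau$ from all the others contribute $T^{2m}O(n^{-\infty})$. The remaining ones split into clusters of $i\ge2$ times each, and a cluster has volume at most $C|J|\tau^{i-1}\le C(\tau|J|)^{i/2}$. Thus $\E|F|^{2m}\le C_m(\tau|J|)^m$ for all $m$, and
\[
|F|\le n^{\eta/2}(\tau|J|)^{1/2}
\]
outside an event of probability $O(n^{-\infty})$.

With high probability this holds simultaneously for all $J$ with integer endpoints, all $|j|\le nT$ and all $\varpi\in T^{-2}\Z$ with $|\varpi|\le nT$. Rounding $J$ and $\varpi$ changes $F$ by $O(1)$. If $|j|$ or $|\varpi|$ exceeds $nT$, one integration by parts in $x$ or $t$ gives $F=O(1)$. Since $\tau\ge c_0$, we conclude that $\sup_j|(G(w))_j|_*\le Cn^{\eta/2}$.

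Now $\partial_x^{\s+2}(\partial^\beta h(w))$ is a finite sum of functions $\partial^\alpha h(w)$ multiplied by products of $x$-derivatives of $w$ and $\bar w$. These products are absolutely convergent sums of exponentials $e^{\ii(jx+\varpi t)}$. Hence
\[
|(\partial^\beta h(w))_j|_*\le Cn^{|\beta|+\eta/2}\min\{1,n/|j|\}^{\s+2},
\]
and \eqref{up} follows by summing over $j$.
\end{proof}

\section{Resonances}\label{res}

Set $P(\theta)=\sw(\theta)e^{-\ii\theta_j}$ if $g=g_j$, and $P(\theta)=\Im(\sw(\theta)e^{-\ii\theta_0})$ if $g=\Im g_0$. With $H=h(\sw)P$ we have
\[
g(t)=\fint_\T H(\{\theta_l+lx-\om_lt\}_l)\,\der x .
\]
We first show that the diffusion coefficient
\[
\Sigma=\int_{-\tau}^\tau\E_\theta\bigl[g(t)\overline{g(0)}\bigr]\der t
\]
does not vanish.

\begin{lemma}\label{variance}
For almost every $p$, the quantity $n^D\Sigma/\tau$ has a positive limit.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $p$. Define $\lambda_l\in\R^D$ and $\cK\subset\R^D$ by
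\[
\begin{array}{lll}
\lambda_l=(l,-\om_l),&\cK=[-\pi,\pi]\times[-c_0,c_0]&\hbox{in case A},\\[2pt]
\lambda_l=(l,-l^2,a_l^2),\quad&\cK=[-\pi,\pi]\times[-\frac\pi2,\frac\pi2]\times[-c_0,c_0]\quad&\hbox{in case B}.
\end{array}
\]
For $s\in\R^D$ write $\lambda s=\{\lambda_l\cdot s\}_l$ and $\cC(s)=\E_\theta[H(\theta+\lambda s)\overline{H(\theta)}]$. Then $\Sigma=\int_{-\tau}^\tau\fint\cC(s)\,\der x\,\der t$, with $s=(x,t)$ in case A and $s=(x,t,\mu t)$ in case B. In the latter case $\fint\cC(x,t,t')\,\der x$ is $\pi$-periodic in $t$, because $l-l^2$ is even, and $Cn$-Lipschitz in $t'$. Averaging over each period we find, in both cases,
\begin{equation}\label{sigma}
\Sigma/\tau=c\int_\cK\cC(s)\,\der s+O(n^{-4}).
\end{equation}

\emph{Decay.} Consider any block of $D+1$ consecutive integers. For almost every $p$,
\begin{equation}\label{block}
\max_{l,l'\,{\rm in\ the\ block}}|e^{\ii\lambda_l\cdot s}-e^{\ii\lambda_{l'}\cdot s}|\ge c|s|\qquad\forall\,s\in\cK .
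\end{equation}
Indeed, the left-hand side controls the distance from $2\pi\Z$ of the finite differences of $l\mapsto\lambda_l\cdot s$ of orders $1,\dots,D$. The difference of order $D$ is the last component of $s$ times an almost surely non-zero number, and has modulus at most $1$ by the choice of $c_0$. So it controls that component. The differences of lower order then control the other components one at a time.

We apply \eqref{bessel} with $m=2$, after expanding the two factors $P$ in Fourier series. The $l$-th factor is $\mathfrak b_l=\mathfrak b(a_l|\xi_1e^{\ii\lambda_l\cdot s}+\xi_2|)$, and we may assume $|\xi_1|\ge cn$. By \eqref{block}, each block contains an index with $\mathfrak b_l\le C(1+n|s|)^{-1/3}$. We use twelve disjoint blocks and nine further indices. The product of the last nine factors is at most the sum of their ninth powers, which is integrable in $\xi_1$ uniformly in $\xi_2$, and vice versa. Since $\|\hat h\|_{L^2}\le C$, Schur's test gives
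\begin{equation}\label{decay}
|\cC(s)|\le C(1+n|s|)^{-4}\qquad\forall\,s\in\cK .
\end{equation}

\emph{Limit.} Let $Z(\theta)=\nabla_s|\sw(\theta+\lambda s)|^{-2}|_{s=0}$. In $\cC(s/n)$ the product of the two cosines equals
\[
\tfrac12\cos(s\cdot Z)+\tfrac12\cos\bigl(2n|\sw|^{-2}+s\cdot Z\bigr)+o(1)
\]
for almost every $\theta$. The law of $|\sw|$ is absolutely continuous, so the second term does not contribute to the limit, by the Riemann--Lebesgue lemma. Moreover $|P|$ does not depend on $n$, and $\lambda_j/n\to0$. Hence
\[
\cC(s/n)\to\cC_\infty(s)=\tfrac12\E_\theta\bigl[|P|^2\chi_\infty(|\sw|^2)^2\cos(s\cdot Z)\bigr].
\]
By \eqref{decay}, $\cC_\infty$ is integrable and $n^D\int_\cK\cC\to\int_{\R^D}\cC_\infty$. Thus $\cC_\infty$ is the Fourier transform of a positive measure with a continuous density, and $\int\cC_\infty$ is proportional to the value of that density at $0$. By \eqref{sigma} it remains to prove that, for small $r$,
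\begin{equation}\label{pos}
\E_\theta\bigl[|P|^2\chi_\infty(|\sw|^2)^2\,\mathbf 1_{|Z|\le r}\bigr]\ge cr^D .
\end{equation}

\emph{Positivity.} It suffices to consider $P=\Im(\sw e^{-\ii\theta_0})=\partial_{\theta_0}|\sw|^2/(2a_0)$, which has the smaller modulus. Let $e_0$ be the zeroth coordinate vector. We have $|\sw|^2=\sum_{l,l'}a_la_{l'}\cos(\theta_l-\theta_{l'})$, and the sequence $\vartheta e_0+\lambda s$ is constant only if $(\vartheta,s)=0$. So the $C^2$ function $(\vartheta,s)\mapsto|\sw(\vartheta e_0+\lambda s)|^2$ has a non-degenerate maximum at $0$, with value $\|a\|_0^2$. Fix a small $\vartheta\ne0$ and maximize locally over $s$. This gives a point $\theta^*$ where $Z=0$, where $\nabla_sZ(\theta^*+\lambda s)|_{s=0}$ is invertible and where $\chi_\infty(|\sw|^2)\ne0$. Also $P(\theta^*)\neq0$, because the critical point $(\vartheta,s)=0$ is isolated.

By the implicit function theorem, for all $\theta$ in a neighbourhood of $\theta^*$ in the product topology, the integrand in \eqref{pos}, evaluated at $\theta+\lambda s$, is at least $c$ for all $s$ in a ball of radius $cr$ contained in $\{|s|\le1\}$. Such a neighbourhood has positive measure. Integrating over $\theta$ and $|s|\le1$, and using translation invariance in $\theta$, we get \eqref{pos}.
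\end{proof}

We shall use twice that only polynomially many modes matter. There are $K_1=K_1(\s,q)$ and, for $n$ large, a deterministic set $\cL\subset\Z$ containing $0$, such that
\begin{equation}\label{L}
\#\cL\le n^{K_1},\qquad\gamma_l\ge n^{-K_1}\quad\forall\,l\in\cL,\qquad\sum_{l\notin\cL}\jap l^\s a_l\le Cn^{-\s-7}.
\end{equation}
It is enough to take all $|l|\le n^{\s+7}$ and, in case B, to discard those with $\gamma_l<n^{-K_1}$.

\begin{proof}[Proof of Proposition \ref{lower}]
Take $K_0=2K_1+16$. Divide $[0,T]$ into $N$ equal intervals $J_i$ and write
\[
Q=\sum_{i=1}^N\Bigl|\int_{J_i}g\Bigr|^2=\sum_{i=1}^N\iint_{J_i\times J_i}g(t)\overline{g(t')}\,\der t\,\der t'=Q_{\rm far}+Q_{\rm near},
\]
according to whether $|t-t'|>\tau$ or not.

The quantity $\E|Q_{\rm far}|^2$ is an integral over two far pairs $(t_1,t_2)$ and $(t_3,t_4)$. By Lemma \ref{isolated} the integrand is $O(n^{-\infty})$, unless each of $t_3,t_4$ is within $\tau$ of $\{t_1,t_2\}$. Hence $\E|Q_{\rm far}|^2\le C\tau^2T^2/N$.

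For the other part we have
\[
Q_{\rm near}=\tau\int_0^T\Gamma(\theta-\om t)\,\der t+O(N\tau^2),\qquad\Gamma(\theta)=\frac{\overline{g(0)}}{\tau}\int_{-\tau}^\tau g(t)\,\der t .
\]
The function $\Gamma$ has mean $\Sigma/\tau$ and satisfies $|\Gamma|\le C$ and $|\partial_{p_l}\Gamma|\le Cn$. In terms of its Fourier coefficients $\Gamma_\nu$,
\begin{equation}\label{erg}
\E_\theta\Bigl|\frac1T\int_0^T\Gamma(\theta-\om t)\,\der t-\frac\Sigma\tau\Bigr|^2\le\sum_{\nu\ne0}|\Gamma_\nu|^2\min\Bigl\{1,\frac4{(T\om\cdot\nu)^2}\Bigr\}.
\end{equation}
By \eqref{L}, changing the angles outside $\cL$ changes $\Gamma$ by $O(n^{-7})$. So the $\nu$ which vanish on $\cL$ contribute $O(n^{-14})$. If $\nu_l\ne0$ for some $l\in\cL$, the integral of the minimum over $p_l$ is at most $C\tau/(\gamma_lT)$, while
\[
\sum_\nu\sup_{p_l}|\Gamma_\nu|^2\le C\int_{-1}^1\sum_\nu\bigl(|\Gamma_\nu|^2+|\partial_{p_l}\Gamma_\nu|^2\bigr)\der p_l\le Cn^2 .
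\]
Summing over $l\in\cL$, the expectation of \eqref{erg} is at most $Cn^{-14}+Cn^{2+2K_1}\tau/T\le Cn^{-14}$.

Altogether, $Q/(\tau T)-\Sigma/\tau$ has $L^2$ norm $O(N^{-1/2})=o(n^{-D})$. By Lemma \ref{variance}, with high probability $Q\ge n^{-D-2\eta}\tau T$, and then one of the $J_i$ has the required property.
\end{proof}

\section{Multiscale summation}\label{multi}

This section is deterministic. Let $\cW$ be the space of the series $\sum_{j,\varpi}c_{j\varpi}e^{\ii(jx+\varpi t)}$, with arbitrary real frequencies $\varpi$, endowed with the norm $\sum\jap j^\s|c_{j\varpi}|$.

\begin{lemma}\label{module}
A bounded real $m$-linear map $M:(X^\s)^m\to X^\s$, applied at each time, maps $\cW^m$ into $\cW$ and $\cW^{m-1}\times\cS$ into $\cS$, with norm at most $2^m\|M\|$.
\end{lemma}

\begin{proof}
Expand each argument in the real basis $\{e^{\ii jx},\ii e^{\ii jx}\}$. Then use that $|\cdot|_*$ is invariant under conjugation and under multiplication by $e^{\ii\varpi t}$.
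\end{proof}

For an interval $J$ set $|J|_T=(|J|/T)^{1/2}$. For a path $v:[0,T']\to X^\s$, with $T'\le T$, let $[v]$ be the smallest constant such that its increment over any interval $J$ has norm at most $[v]\,|J|_T$.

\begin{lemma}\label{young}
Let $Y(t,v)$ be continuous for $t\in[0,T']$ and $v$ in a ball of $X^\s$, with values in a Banach space. Assume that, for all $v,v'$ in the ball, all $t$ and all $J$,
\[
\Bigl\|\int_J(Y(t,v)-Y(t,v'))\,\der t\Bigr\|\le L|J|_T\|v-v'\|_\s,\qquad\|Y(t,v)-Y(t,v')\|\le L\|v-v'\|_\s .
\]
Then, for any path $v$ in the ball and any $J=[t_1,t_2]$,
\[
\Bigl\|\int_J\bigl(Y(t,v(t))-Y(t,v(t_1))\bigr)\der t\Bigr\|\le CL\,[v]\,|J|_T^2\log T .
\]
\end{lemma}

\begin{proof}
Divide $J$ into $2^m$ equal parts, and let $S_m$ be the integral of $Y$ over $J$ with $v$ frozen at the left endpoint of each part. The first assumption gives $\|S_{m+1}-S_m\|\le L[v]|J|_T^2$. By the second one, $S_m$ differs from $\int_JY(t,v(t))\der t$ by at most $L[v]|J|2^{-m/2}$. Take $m=\lceil2\log_2T\rceil$.
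\end{proof}

Let $\Phi(u)=u+O(\|u\|_\s^3)$ be real analytic near $0\in X^\s$, and set $\Phi_\e(\zeta)=\e^{-1}\Phi(\e\zeta)$. Given $\om'\in\R^\Z$, $z^0\in X^\s$ and $\delta>0$, let $U_t$ be the Fourier multiplier $e^{-\ii\om_j't}$, and define
\begin{equation}\label{Y}
\begin{gathered}
Y(t,v)=-\delta\,U_{-t}D\Phi_\e(\zeta)[\ii h(\zeta)\zeta],\qquad\zeta=\Phi_\e^{-1}\bigl(U_t(z^0+v)\bigr),\\
Y^0(t)=-\ii\delta\,U_{-t}[h(w)w],\qquad\Lambda=\delta(\tau T)^{1/2}n^{\s+1+\eta}.
\end{gathered}
\end{equation}

\begin{prop}\label{nonlinear}
Let $\varrho\le n^{-2}$, and let $r$ be a fixed integer with $\sqrt T(n\varrho)^r\le1$ and $3(r+\s+5)<2k$. Assume that \eqref{up} holds for $|\beta|\le r$, that $\|U_tz^0-w\|_\cW\le\varrho$, and that either $\Phi$ is the identity or $\e^2\le\varrho$. Then, for any path $v$ on $[0,T']$ with $\|v(0)\|_\s+[v]\le\varrho$ and any $J\subset[0,T']$,
\[
\Bigl\|\int_JY^0\,\der t\Bigr\|_\s\le C\Lambda|J|_T,\qquad\Bigl\|\int_J\bigl(Y(t,v(t))-Y^0(t)\bigr)\der t\Bigr\|_\s\le C(n\varrho\log n)\,\Lambda|J|_T .
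\]
\end{prop}

\begin{proof}
The operator $U_{-t}$ is an isometry of $\cS$, and $\|\int_JG\,\der t\|_\s\le(\tau|J|)^{1/2}\|G\|_\cS$. So the first bound follows from \eqref{up} and Lemma \ref{module}.

Let $v$ be constant, with $\|v\|_\s\le\varrho$, and write $\zeta=w+d$. We apply Lemma \ref{module} to the Taylor series of $\Phi_\e^{\pm1}$, whose term of degree $m\ge3$ has norm at most $C^m\e^{m-1}$. It shows that $\|d\|_\cW\le C\varrho$, and that $D\Phi_\e(\zeta)$ differs from the identity by $O(\varrho)$ as an operator on $\cS$. Both objects are $C$-Lipschitz in $v$. Define $Y^r$ by replacing $h(\zeta)$ in \eqref{Y} with its Taylor polynomial
\[
\sum_{|\beta|\le r}\frac1{\beta!}\,\partial^\beta h(w)\,d^{\beta_1}\bar d^{\beta_2}.
\]
By \eqref{up} and Lemma \ref{module}, $\|\int_J(Y^r(t,v)-Y^0)\der t\|_\s\le Cn\varrho\Lambda|J|_T$, and $Y^r$ satisfies the first assumption of Lemma \ref{young} with $L=Cn\Lambda$.

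For $\zeta$ in a bounded subset of $X^\s$, the chain rule and the embedding $H^1\subset X^0$ give $\|G(\zeta)\|_\s\le C\|G\|_{C^{\s+1}}$. Hence $\|\partial^\beta h(\zeta)\|_\s\le Cn^{|\beta|+\s+1}$ for $|\beta|\le r+1$. It follows that $Y^r$ is Lipschitz in $v$ with constant $C\delta n^{\s+2}\le Cn\Lambda$, which is the second assumption. By Taylor's formula it also follows that
\[
\|Y(t,v)-Y^r(t,v)\|_\s\le C\delta n^{\s+1}(n\varrho)^{r+1}\le Cn\varrho\Lambda/T .
\]
We conclude by applying Lemma \ref{young} to $Y^r$, since $\log T\le C\log n$.
\end{proof}

\section{Growth of the Sobolev norm}\label{growth}

Here we are in case A with $\s=1$. Let $\mathcal A_k$ be the family of the functions
\[
\chi(y)=\prod_{i\ge1}\frac{(1+s_i)y}{y+s_i},\qquad s_i>0,\qquad s_1,\dots,s_k\ge1,\qquad\sum_{i>k}s_i\le2 .
\]
They are holomorphic for $\Re y>0$, and
\begin{equation}\label{Ak}
|\chi(y)|\le2^ke^2|y|^k\quad\hbox{for }\Re y>0,\qquad\chi(y)\ge\min\{1,y\}^ke^{-2/y}\quad\hbox{for }y>0 .
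\end{equation}

\begin{lemma}\label{fixedk}
Fix $k\ge K_0+21$. Let $\chi\in\mathcal A_k$ and $n^{-k-1}\le\delta\le n^{-(k-1)/2}$. With probability tending to $1$ as $n\to\infty$, uniformly in $\chi$ and $\delta$, every $H^{20}$ solution of
\begin{equation}\label{rescaled}
\ii\zeta_t=-\zeta_{xx}+V*\zeta+\delta\chi(|\zeta|^2)\cos(n/|\zeta|^2)\,\zeta
\end{equation}
with $\|\zeta(0)-\phi\|_1\le n^{-5}$ satisfies $\|\zeta(t)\|_{H^{20}}\ge n^{3/4}$ for some $t\ge0$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence of an arbitrary sequence $(n,\chi_n,\delta_n)$. By \eqref{Ak} and Montel's theorem we may assume that $\chi_n$ converges to a function which is positive on $(0,\infty)$. If $a$ is random, we condition on it and use dominated convergence at the end. We multiply $\chi_n$ by a fixed cut-off equal to $1$ on $[0,(\|a\|_0+1)^2]$, which does not affect the solutions while they stay in the region considered below. By the Cauchy estimates the result is admissible of order $k$.

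Define $T$ by $\delta(\tau T)^{1/2}=n^{-6-5\eta}$, so that $n^{k-14}\le T\le n^{2k}$, and take
\[
\Lambda=n^{-4-4\eta},\qquad\varrho=n^{-4-3\eta},\qquad r=\lceil k/3\rceil .
\]
We work on the event where the conclusions of Propositions \ref{upper} (for $|\beta|\le r$) and \ref{lower} (for $g=g_j$) hold. Then Proposition \ref{nonlinear} applies with $\Phi$ the identity, $\om'=\om$ and $z^0=\phi$. Writing $\zeta=U_t(\phi+v)$, equation \eqref{rescaled} becomes $\dot v=Y(t,v)$.

As long as $\|v(0)\|_1+[v]\le\varrho$ on $[0,T']$, Proposition \ref{nonlinear} improves this bound to $n^{-5}+C\Lambda\le\varrho/2$. Since $v$ is $C^1$, the seminorm depends continuously on $T'$. Hence the solution exists, and the bound holds, up to $T'=T$. Let $J=[t_1,t_2]$ be the interval given by Proposition \ref{lower}. Since $Y_j^0=-\ii\delta e^{\ii\theta_j}g_j$ and $N=\lceil n^{4+\eta}\rceil$,
\[
|v_j(t_2)-v_j(t_1)|\ge\bigl(n^{-7-6\eta}-Cn^{-7-7\eta}\log n\bigr)N^{-1/2}\ge2n^{-9-7\eta}.
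\]
So $|\zeta_j|=|\phi_j+v_j|\ge n^{-9-7\eta}$ at $t_1$ or at $t_2$. At that time $\|\zeta\|_{H^{20}}\ge j^{20}|\zeta_j|\ge n^{1-27\eta}\ge n^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $k\ge K_0+21$, choose $n_k$ so that the probability in Lemma \ref{fixedk} is at least $1-1/k$ for all $n\ge n_k$. Take any sequence with $y_1\le1/2$, $y_{i+1}\le y_i^2$ and $y_k\le1/n_k$. The product $\Pi(y)$ in \eqref{f} is holomorphic for $\Re y>0$, where $|\Pi(y)|\le C_m|y|^m$ for all $m$. By the Cauchy estimates $f$ is $C^\infty$.

Given a small $\e$, let $k$ be such that $y_{k+1}<\e^2\le y_k$. Then $\zeta=u/\e$ solves \eqref{rescaled} with $n=\e^{-2}\ge n_k$, $\delta=\Pi(\e^2)$ and $\chi(y)=\Pi(\e^2y)/\delta$. This $\chi$ belongs to $\mathcal A_k$, with $s_i=y_i/\e^2$. Since $y_{k-1}\ge\sqrt{y_k}\ge\e$,
\[
e^{-2}\e^{2k}\le\delta\le(\e^2/y_{k-1})^{k-1}\le\e^{k-1}.
\]
Thus Lemma \ref{fixedk} applies. With probability at least $1-1/k$, every solution with $\|u(0)-\e\phi\|_1\le\e n^{-5}=\e^{11}$ reaches the norm $\e n^{3/4}=\e^{-1/2}$. Finally, $k\to\infty$ as $\e\to0$.
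\end{proof}

\section{Normal forms}\label{nf}

To prove Theorem \ref{main2} we perturb a nonlinearity $f_0$ for which \eqref{nls} is integrable to high order. In case A, $f_0$ is any polynomial with $f_0(0)=0$ and $f_0'(0)\ne0$. In case B, $f_0(y)=y$ near $0$. We write $I_l=|z_l|^2$.

\begin{lemma}\label{normal}
Given $K_2\ge4$ and $\iota>0$, there are $\s\ge1$, with $\s=1$ in case {\rm B}, and a map $z=\Phi(u)=u+O(\|u\|_\s^3)$, real analytic near $0\in X^\s$, with the following properties. For $V$ outside a set of probability $\iota$, equation \eqref{nls} with $f=f_0$ becomes
\[
\dot z_j=-\ii\Omega_j(I)z_j+R_j(z),\qquad\Omega_j(I)=j^2+V_j+f_0'(0)\Bigl(2\sum_lI_l-I_j\Bigr)+\Omega_j'(I),
\]
where $\Omega_j'$ is real and
\begin{equation}\label{nfb}
\|R(z)\|_\s\le C\|z\|_\s^{K_2+1},\qquad|\Omega_j'|\le C\|z\|_\s^4,\qquad|\partial_{I_l}\Omega_j'|\le C\jap l^{2\s}\|z\|_\s^2 .
\end{equation}
In case {\rm A}, $\Phi$ and $\Omega'$ are defined for all $V$, with uniform bounds, and are $C^1$ in $V$. Moreover $\partial_{V_l}\Phi=O(\|u\|_\s^3)$ and $\partial_{V_l}\Omega_j'=O(\|z\|_\s^4)$, uniformly in $j$ and $l$.
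\end{lemma}

\begin{proof}
\emph{Case A.} This is the Birkhoff normal form of refs.~\cite{BG,Gr}. We recall the construction, in order to check it in $X^\s$ and to follow the dependence on $V$. Consider monomials $z_{j_1}\cdots z_{j_m}\bar z_{l_1}\cdots\bar z_{l_m}$ with $m\ge2$ and $\sum j_i=\sum l_i$. Let $\mathfrak m$ be the third largest among the $\jap{j_i}$ and $\jap{l_i}$. Call a polynomial \emph{tame} if it consists of such monomials and its coefficients, with their first derivatives in $V$, are bounded by $C\mathfrak m^C$. The nonlinear part of the Hamiltonian is tame.

The Poisson bracket preserves tameness. Indeed, the contracted index is determined by the momentum, and is at most a constant times the largest remaining index of either factor. Hence the $\mathfrak m$ of each factor is at most a constant times that of the result. The vector field of a tame polynomial is bounded on $X^\s$ for $\s$ large, because the output index is controlled by the largest input index, and $\mathfrak m$ by the second largest.

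The divisor of a monomial of degree at most $K_2+2$ is $\om\cdot\nu$, with $\nu=\sum_i(e_{j_i}-e_{l_i})$. If $\nu\neq0$, let $\mathfrak n$ be the largest $\jap l$ with $\nu_l\ne0$. The probability that $|\om\cdot\nu|\le s$ is at most $Cs\mathfrak n^q$. So, outside a set of probability $\iota$, one has $|\om\cdot\nu|\ge c\,\mathfrak n^{-C}$ for all such $\nu$.

Moreover $|\om\cdot\nu|\le1$ implies $\mathfrak n\le C\mathfrak m^2$. To see this, cancel the common indices and let $i,i'$ be the two largest remaining ones. If they enter $\nu$ with the same sign, then $i^2+i'^2\le C\mathfrak m^2$. Otherwise $0<|i-i'|\le C\mathfrak m$ and $|i+i'|\le|i^2-i'^2|\le C\mathfrak m^2$. Thus $|\om\cdot\nu|\ge c\,\mathfrak m^{-C}$ on the good set.

Multiply $1/(\om\cdot\nu)$ by a smooth cut-off, equal to $1$ where this bound holds and to $0$ where it fails by a factor $2$. The usual Lie algorithm then produces finitely many tame generating functions, defined for all $V$, and $\Phi^{-1}$ is the composition of their time-one flows. On the good set it removes all the monomials with $\nu\ne0$ up to degree $K_2+2$. What remains, up to that degree, is a tame polynomial in the actions. Its quartic part is $\frac12f_0'(0)(2(\sum I_l)^2-\sum I_l^2)$. The coefficient of $I_{j_1}\cdots I_{j_m}$ is bounded by a power of the second largest $\jap{j_i}$, and this gives the bounds on $\Omega'$ for $\s$ large.

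\emph{Case B.} We use the following result of Maspero \cite[Theorem 1.1]{Ma}, after rescaling $x$, $t$ and $u$. There is a map $\Phi$ which conjugates the defocusing cubic NLS flow near $0$ to $z_j\mapsto e^{-\ii\Omega_j(I)t}z_j$. Both $\Phi$ and $\Psi=\Phi^{-1}$ are majorant analytic near $0\in X^1$, and differ from the identity by $O(\|\cdot\|_1^3)$. Thus $R=0$, and only the frequencies have to be estimated.

For a majorant analytic map $G$, let $z_j[G]_j(I)$ be the sum of the monomials of the form $z_jI^\alpha$ in $G_j$. If $G=O(\|z\|_1^m)$ with $m\ge3$, the Cauchy estimates for the first and third derivatives of the majorant give
\[
|[G]_j|\le C\|z\|_1^{m-1},\qquad|\partial_{I_l}[G]_j|\le C\jap l^2\|z\|_1^{m-3}.
\]
Let $z$ be finitely supported, with $z_j\ne0$. Insert $\Psi(e^{-\ii\Omega t}z)$ into the $j$-th equation and take the Fourier coefficient of $e^{\ii\arg z_j}$ on the torus through $z$. This gives
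\[
(\Omega_j-j^2)[\Psi]_j=[\,|\Psi|^2\Psi\,]_j ,
\]
which determines $\Omega_j$ for all small $z$ by continuity. Since $[\,|z|^2z\,]_j=2\sum I_l-I_j$, we obtain \eqref{nfb} by applying the above estimates to $\Psi(z)-z$ and to $|\Psi|^2\Psi-|z|^2z$.
\end{proof}

\section{Destruction of the tori}\label{destr}

Fix $\chi\in C_c^\infty(0,\infty)$ equal to $1$ at all possible values of $\|a\|_0^2$. It is admissible of every order.

\begin{prop}\label{twist}
Let $f_0$ be as in Section \ref{nf}, and fix an integer $\ell\ge10$, $\kappa\in(0,1]$ and $\iota>0$. If $b>0$ is small enough, the following holds for
\begin{equation}\label{fe}
f(y)=f_0(y)+\e^\ell\chi(y/\e^2)\cos(n\e^2/y),\qquad n=\e^{-b}.
\end{equation}
With probability at least $1-\iota-o(1)$ as $\e\to0$, the solution with datum $\e\phi$ exists on an interval $[0,T]$, and
\begin{equation}\label{defect}
\inf_{\varpi\in\R}\ \max_{0\le t\le T}|u_0(t)-e^{-\ii\varpi t}u_0(0)|>\e^{1+\kappa}.
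\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{normal} with $K_2=2\ell$. This fixes $\s$, and hence $K_0$ and $K_1$, independently of $b$. Take $\mu=\e^2$ in case B, and set
\[
\delta=\e^\ell,\qquad\varrho=n^{-\s-5},\qquad\e^2\Lambda T=\varrho/n ,
\]
where the last relation, with $\Lambda$ as in \eqref{Y}, defines $T$. For $b$ small we have $\e^{-6}\le T\le\e^{-\ell}$. Hence $\Lambda\le\e^4$, and the requirements $T\ge n^{K_0}\tau$ and $\e^2\le\varrho\le n^{-5}$ are met. Once $b$ is chosen, we fix $r$ and then $k$ as required in Proposition \ref{nonlinear}.

\emph{Step 1: the free wave.} Let $z^0=\Phi_\e(\phi)$ and $\om'_j=\Omega_j(\e^2|z^0|^2)$. By Lemma \ref{normal},
\[
\om_j'=\om_*+\om_j(p)+O(\e^2\mu),
\]
where $\om_*=0$ in case A and $\om_*=2\e^2\sum a_l^2$ in case B. The derivatives of the error with respect to each $p_l$ obey the same bound. Define $\tilde p$ by $\om_l(\tilde p)=\om'_l-\om_*$ for $l\in\cL$, and $\tilde p_l=p_l$ otherwise. By \eqref{L}, $\tilde p_l-p_l$ and its first derivatives are $O(\e^2n^{K_1})$.

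Fix $\theta$ and the $p_l$ with $l\notin\cL$. For $b$ small, the map $p\mapsto\tilde p$ is injective on the cube $[-1,1]^\cL$, has Jacobian $1+o(1)$, and maps all but a fraction $o(1)$ of the cube into the cube. Hence, with high probability, the conclusions of Propositions \ref{upper} and \ref{lower}, with $g=\Im g_0$, hold at $(\theta,\tilde p)$. We work on this event and assume that $V$ is not exceptional. From now on $w$ is $e^{-\ii\om_*t}$ times the free wave built from $(\theta,\tilde p)$, as allowed by Remark \ref{gauge}. Its frequencies coincide with $\om'$ on $\cL$, so that
\[
\|U_tz^0-w\|_\cW\le C\e^2n^{K_1}+Cn^{-\s-7}\le\varrho .
\]

\emph{Step 2: a priori bounds.} Write $\Phi(u(t))=\e U_t(z^0+v(t))$ and $I_j(t)=|z_j^0+v_j(t)|^2$. Then $v(0)=0$ and
\begin{equation}\label{veq}
\dot v_j=-\ii\Delta_j(z_j^0+v_j)+\dot F_j,\qquad\dot I_j=2\Re\bigl(\overline{(z_j^0+v_j)}\,\dot F_j\bigr),
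\end{equation}
where $\Delta_j(t)=\Omega_j(\e^2I(t))-\om_j'$, $F(0)=0$ and $\dot F=Y(t,v)+O(\e^{2\ell})$ in $X^\s$.

Suppose that $[v]\le\varrho$ on $[0,T']$, and set $\Lambda'=(n\varrho\log n)\Lambda$. We have $\e^{2\ell}T\le\delta\le\Lambda'$. So Proposition \ref{nonlinear} gives $\|\int_J(\dot F-Y^0)\der t\|_\s\le C\Lambda'|J|_T$ and $[F]\le C\Lambda$. We also have $\|\dot F\|_\s\le C\delta n^{\s+1}\le C\Lambda$. Therefore Lemma \ref{young} applies, with $L=C\Lambda$, to the map $(t,v)\mapsto\{\bar v_j\dot F_j(t)\}_j\in X^{2\s}$. For $J=[t_1,t_2]$ it yields
\begin{equation}\label{act}
I(t_2)-I(t_1)=\Bigl\{2\Re\Bigl(\overline{z_j^0}\int_JY_j^0\,\der t\Bigr)\Bigr\}_j+O(\Lambda'|J|_T)\qquad\hbox{in }X^{2\s}.
\end{equation}
In particular this increment is $O(\Lambda|J|_T)$, and by \eqref{nfb}
\begin{equation}\label{holder}
\sup_j|\Delta_j(t_2)-\Delta_j(t_1)|\le C\e^2\Lambda|J|_T,\qquad\Delta_j(0)=0 .
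\end{equation}
Then \eqref{veq} gives $[v]\le C\Lambda+C\e^2\Lambda T\le C\varrho/n$. By continuity the solution exists, and all these bounds hold, on $[0,T]$.

\emph{Step 3: the frequency moves.} Let $J=[t_1,t_2]$ be the interval given by Proposition \ref{lower}. Since $h$ is real,
\[
\sum_j\Re\bigl(\overline{z_j^0}Y_j^0\bigr)=\delta\Im\fint_\T h(w)\,w\,\overline{(U_tz^0-w)}\,\der x .
\]
By Lemma \ref{module} and \eqref{act}, the increment of $\sum_jI_j$ over $J$ is then $O(\Lambda'|J|_T)$. On the other hand $z_0^0=a_0e^{\ii\theta_0}+O(\e^2)$ and $Y_0^0=-\ii\delta e^{\ii\theta_0}g_0$. So \eqref{act} gives
\[
|I_0(t_2)-I_0(t_1)|\ge2a_0\delta\Bigl|\int_J\Im g_0\,\der t\Bigr|-C\Lambda'|J|_T\ge n^{-\s-3}\Lambda|J|_T ,
\]
where we used $D\le3$ and $\Lambda'=n^{-\s-4}\Lambda\log n$. The increment of $\Omega_0'$ is $O(\e^4\Lambda|J|_T)$. Since $f_0'(0)\ne0$ and $|J|_T=N^{-1/2}\ge n^{-7/2}$, we obtain
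\begin{equation}\label{moves}
|\Delta_0(t_2)-\Delta_0(t_1)|\ge n^{-\s-7}\e^2\Lambda .
\end{equation}

\emph{Step 4: conclusion.} Let $\psi(t)=\int_0^t\Delta_0$. By \eqref{veq}, the derivative of $e^{\ii\psi}(z_0^0+v_0)$ is $e^{\ii\psi}\dot F_0$. An integration by parts shows that its integral is $O(\Lambda)$. Hence
\[
u_0(t)=e^{-\ii\om_0't-\ii\psi(t)}u_0(0)+O(\e^3),\qquad|u_0(0)|=\e a_0 .
\]
If \eqref{defect} fails, then by continuity in $t$ there is $\varpi$ with $|\psi(t)-\varpi t|\le C\e^\kappa$ on $[0,T]$. Average $\Delta_0$ over an interval of length $\e^{\kappa/2}T$ containing $t$, and use \eqref{holder}. This gives, for all $t\in[0,T]$,
\[
|\Delta_0(t)-\varpi|\le C\frac{\e^{\kappa/2}}T+C\e^2\Lambda\,\e^{\kappa/4}=C\e^2\Lambda\bigl(\e^{\kappa/2}n^{\s+6}+\e^{\kappa/4}\bigr).
\]
For $b$ small this contradicts \eqref{moves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mathcal O_m$ be the set of $f\in\cF$ with the following property: for some $\e<1/m$, with probability larger than $1-1/m$, the solution with datum $\e\phi$ satisfies \eqref{defect} with $\kappa=1/m$ on some compact interval of existence. This set is open, by the continuous dependence of the solutions on $f$ and Fatou's lemma.

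It is also dense. The functions $f_0$ of Section \ref{nf} are dense in $\cF$; in case A this holds up to an additive constant, which only shifts $\varpi$. Moreover, for $b\le1$, the perturbation in \eqref{fe} vanishes near $0$ and has $C^i$ norm $O(\e^{\ell-3i})$. Since $\ell$ is arbitrary, density follows from Proposition \ref{twist} with $\iota=1/(2m)$.

The space $\cF$ is completely metrizable, so $\bigcap_m\mathcal O_m$ is residual and dense. For $f$ in this intersection, let $\e_m$ be the amplitude provided by $\mathcal O_m$. Whenever $1/m\le\kappa$, the solution with datum $\e_m\phi$ is of KAM type with exponent $\kappa$ with probability less than $1/m$.
\end{proof}

\end{document}
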